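\documentclass[12pt]{article}
\usepackage{amsmath, amssymb, amsfonts, amsthm}
\title{Spectral Gap for Almost Every Generating Set of the Nottingham Group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{propn}[thm]{Proposition}
\newtheorem{coroll}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmrk}[thm]{Remark}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathcal{N}}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\maketitle

\begin{abstract}
We prove that Haar-almost every generating tuple of the Nottingham group of a finite field of odd characteristic has a spectral gap. This is the analogue, for the Nottingham group, of a conjecture of Gamburd, Jakobson and Sarnak on $SU(2)$. For such tuples the congruence quotients are expanders, and their diameters and mixing times are logarithmic in their orders, which is best possible. The main step holds in every characteristic: it shows that sets whose size is a small power of the order of the quotient expand almost as well as in a tree.
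\end{abstract}

\section{Introduction}

Let $U$ be a compact group and let $S=(s_1,\ldots,s_k)\in U^k$. The simple random walk driven by $S$ is governed by the operator
\[
(T_Sf)(x)=\frac{1}{2k}\sum_{i=1}^k\big(f(s_ix)+f(s_i^{-1}x)\big)
\]
on $L^2(U)$. Write $\rho(U,S)$ for its norm on the functions of mean zero. The tuple $S$ has a \emph{spectral gap} in $U$ if $\rho(U,S)<1$. When $U$ is profinite, this makes the Cayley graphs of its finite quotients a family of expanders. Their diameters and mixing times are then as small as a counting argument allows, up to a constant factor.

The Solovay--Kitaev procedure bounds these diameters by a power of the logarithm of the order, for many profinite groups and for all generating sets. It stops short of a spectral gap. The known constructions of spectral gaps in compact Lie groups and in $p$-adic groups use generators of an arithmetic nature, and such generators form a null set. In this paper we exhibit a pro-$p$ group in which almost every generating tuple has a spectral gap.

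\subsection{Statement of Results}

Let $q$ be a power of a prime $p$. The \emph{Nottingham group} $\N_q$ is the set $t+t^2\F_q[[t]]$ with the product $xy=x\circ y$. It is a pro-$p$ group, filtered by the open normal subgroups
\[
K_n=t+t^{n+1}\F_q[[t]],\qquad |\N_q/K_n|=q^{n-1}.
\]
Generation is always meant topologically, and ``almost every'' refers to Haar measure.

\begin{thm}\label{main}
Let $p\geq3$ and $k\geq2$. For almost every $S\in\N_q^k$ the following holds. If $S$ generates an open subgroup $U$ of $\N_q$, then $\rho(U,S)<1$. In particular, almost every generating $k$-tuple of $\N_q$ has a spectral gap.
\end{thm}

If $q=p^f$ and $k\geq2f$, then the generating $k$-tuples form a non-empty open set (see Section \ref{RW}). For $q=p$ the theorem therefore applies to pairs. As far as we know, no finite subset of $\N_q$ was previously known to have a spectral gap, and no infinite finitely generated pro-$p$ group was known to have one for almost every generating tuple.

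Write $\diam(\N_q/K_n,S)$ for the least $l$ such that every element of $\N_q/K_n$ is a word of length at most $l$ in $S$.

\begin{coroll}\label{diamcor}
Let $q=p^f$ with $p\geq3$, and let $k\geq2f$.
\begin{itemize}
\item[(i)] For almost every generating $S\in\N_q^k$ there exist $c,C>0$ such that, for all $n\geq 2$,
\[
c\log|\N_q/K_n|\leq\diam(\N_q/K_n,S)\leq C\log|\N_q/K_n|.
\]
\item[(ii)] For every $\epsilon>0$ there exists $\gamma>0$ such that, for all $n\geq3$, a uniformly random generating $k$-tuple $S$ of $\N_q/K_n$ satisfies $\rho(\N_q/K_n,S)\leq1-\gamma$ with probability at least $1-\epsilon$.
\end{itemize}
\end{coroll}

Now compose $l$ independent series, each drawn uniformly from the list $s_1^{\pm1},\ldots,s_k^{\pm1}$, and write the result as $t+\sum_{i\geq2}A_i^{(l)}t^i$. Let $d_n(l)$ be the total variation distance from the law of $(A_2^{(l)},\ldots,A_n^{(l)})$ to the uniform law on $\F_q^{n-1}$.

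\begin{coroll}\label{rwcor}
Let $p\geq3$. For almost every generating $S\in\N_q^k$ there exists $\rho<1$ such that, for all $n\geq2$, $l\geq0$ and $\alpha_2,\ldots,\alpha_n\in\F_q$,
\[
\Big|\mathbb{P}\big[A_2^{(l)}=\alpha_2,\ldots,A_n^{(l)}=\alpha_n\big]-q^{1-n}\Big|\leq\rho^l .
\]
Moreover $1-(2k)^lq^{1-n}\leq d_n(l)\leq q^{n/2}\rho^l$, so the mixing time on $\N_q/K_n$ has order exactly $n$.
\end{coroll}

The principal ingredient is a sharp estimate for small sets. It needs no hypothesis on the characteristic or on the subgroup generated.

\begin{thm}\label{small}
Let $p$ be any prime and $k\geq2$. For almost every $S\in\N_q^k$ and every $\epsilon>0$ there exists $c>0$ with the following property. For all sufficiently large $n$, every non-empty $A\subseteq\N_q/K_n$ with $|A|\leq e^{cn}$ satisfies
\[
\sum_{i=1}^k|s_iA\,\triangle\,A|\geq(2k-2-\epsilon)|A|.
\]
\end{thm}

The number $2k-2$ is the isoperimetric constant of the $2k$-regular tree, and cannot be increased.

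\subsection{Background}

Our starting point is Bradford's paper \cite{Br}. It proves that for $p\geq3$ every generating set of $\N_q/K_n$ has diameter at most $C(q)n^{C}$, the proof giving $C=12$. It deduces a polynomial bound for the mixing time, whose determination it records as a problem of Diaconis. Polynomial diameter bounds for these quotients also follow from the recent general results of Eberhard, Maini, Sabatini and Tracey \cite{EMST}. Corollaries \ref{diamcor} and \ref{rwcor} give the true order of both quantities for almost every generating tuple. Szegedy \cite{Sz} proved that random elements of the Nottingham group almost surely generate a free group, and Theorem \ref{small} is a strong quantitative form of this.

Gamburd, Jakobson and Sarnak \cite{GJS} conjectured that almost every tuple in $SU(2)$ has a spectral gap. The tuples with a gap are known to be either null or conull \cite{Fi,PS}. A gap is known for dense subgroups with algebraic entries \cite{BG2,BdS}, and there are parallel results for $p$-adic groups \cite{BG3,SG}. For arbitrary generators, Varj\'u \cite{Va} obtains gaps which decay polylogarithmically. Random generators do give expanders in finite simple groups of Lie type of bounded rank \cite{BG1,BGGT}. There one bounds the probability that a word vanishes by counting points on a variety. Along a congruence tower this count is too weak, since a word map may vanish to high order. For the Nottingham group there is the further difficulty that it is not linear: it contains every countably based pro-$p$ group \cite{Ca}.

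Our proof runs as follows. Perturbing a generator by an element of $K_m$ changes the value of a word modulo $K_{2m}$ through a linear map, a Fox derivative \cite{Fox}. For a random tuple, a short word can be a relation only if this map has small rank. (Exposing the randomness one layer at a time is in the spirit of Bilu and Linial \cite{BL}.) The map is a sum of substitution operators, one for each edge of the corresponding cycle in the Cayley graph. By interpolation, as in Dedekind's lemma on independence of characters, we can isolate the edges lying over a single edge of a much smaller Cayley graph. The Frobenius map lets us do this with a polynomial having few monomials. The conclusion is that a short cycle cannot pass over that edge just a few times in a well-separated way.

This restriction lets us replace a small subgraph with many edges by a much smaller one, losing only an arbitrarily small amount of edge density. As the losses can be made summable, the step can be iterated indefinitely, and Theorem \ref{small} follows. To reach Theorem \ref{main} we follow the outline of Bourgain and Gamburd \cite{BG1}, for which we prove a product theorem in $\N_q$.

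The method uses the multiplication of power series in an essential way, and we do not obtain the conjecture for $SU(2)$ or for $SL_d(\Z_p)$. Nor do we decide whether \emph{every} generating tuple of $\N_q$ has a spectral gap.

Section \ref{Prelim} fixes notation. Section \ref{Cycles} contains the restriction on short cycles, which is the only place where randomness is used. Theorem \ref{small} is proved in Section \ref{SmallSection}, the product theorem in Section \ref{Products}, and Theorem \ref{main} in Section \ref{Gap}. The corollaries are derived in Section \ref{RW}.

\section{The Nottingham Group and its Cayley Graphs}\label{Prelim}

Throughout, $G=\N_q$, $G_n=G/K_n$ and $k\geq2$. The prime $p$ is arbitrary until Section \ref{Products}. Logarithms are natural, and $\nu$ is the $t$-adic valuation.

Two elements of $G$ are congruent modulo $K_n$ exactly when they agree modulo $t^{n+1}$. For $x,y,g,h\in G$ with $x\neq y$,
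\begin{equation}\label{biinv}
gxh-gyh\ \text{ and }\ x-y\ \text{ have the same term of lowest degree.}
\end{equation}
If $x=t+\lambda t^{j+1}+O(t^{j+2})$ with $\lambda\neq0$, we say that $x$ has \emph{depth} $j$ and \emph{leading coefficient} $\lambda$. These notions make sense in $G_n$ when $j<n$. For $x=t+\lambda t^{i+1}+\cdots\in K_i$ and $y=t+\mu t^{j+1}+\cdots\in K_j$, Taylor expansion gives the familiar formula
\begin{equation}\label{comm}
xy-yx=(i-j)\lambda\mu\,t^{i+j+1}+O(t^{i+j+2}).
\end{equation}
By (\ref{biinv}) the same formula holds for $[x,y]-t$, where $[x,y]=xyx^{-1}y^{-1}$. In particular $[K_i,K_j]\subseteq K_{i+j}$.

Fix $S\in G^k$. Let $X_n$ be the graph with vertex set $G_n$ which has, for each $x\in G_n$ and $1\leq i\leq k$, an edge with \emph{label} $i$, \emph{tail} $x$ and \emph{head} $s_ix$. It is $2k$-regular, and may have loops and multiple edges. Paths may traverse edges in either direction, and may backtrack. For $m\leq n$ the projection $X_n\to X_m$ is a covering map. Hence the girth $g(n)$ of $X_n$ is non-decreasing in $n$. Right translations are automorphisms of these graphs, compatible with the projections. For $x,y\in G_n$ put
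\[
\omega(x,y)=\max\{j\leq n: x\equiv y \bmod K_j\}.
\]

\begin{defn}
The \emph{density} of a non-empty finite graph $Y$, with $v(Y)$ vertices and $e(Y)$ edges, is $e(Y)/v(Y)$. For $1<\delta\leq2$, let $\Theta(\delta,n)$ be the least value of $\log v(Y)$ over subgraphs $Y\subseteq X_n$ of density at least $\delta$.
\end{defn}

Since $X_n$ has density $k$, such subgraphs exist. Clearly $\Theta$ is non-decreasing in $\delta$. The next lemma shows that it is also non-decreasing in $n$.

\begin{lem}\label{proj}
If $Y\subseteq X_n$ has density at least $\delta$ and $m\leq n$, then the image of $Y$ in $X_m$ has at least $e^{\Theta(\delta,m)}$ vertices.
\end{lem}

\begin{proof}
Let $f(x)$ be the number of vertices of $Y$ over $x\in G_m$. For $j\geq1$ let $Y_j$ be the subgraph of $X_m$ induced on $\{f\geq j\}$. At most $\min(f(x),f(y))$ edges of $Y$ lie over any given edge with ends $x,y$. Thus $\sum_je(Y_j)\geq e(Y)$, while $\sum_jv(Y_j)=v(Y)$. So some non-empty $Y_j$ has density at least $\delta$.
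\end{proof}

\section{Short Cycles for Random Generators}\label{Cycles}

Let $V_m=t^{m+1}\F_q[[t]]/t^{2m+1}\F_q[[t]]$, an $\F_q$-space of dimension $m$. The map $\xi\mapsto t+\xi$ is an isomorphism from $V_m$ to $K_m/K_{2m}$. Under it, conjugation $u\mapsto z^{-1}uz$ by $z\in G$ becomes
\[
\xi\longmapsto \xi(z)/z',
\]
where $z'=dz/dt$. This linear map depends only on $z$ modulo $K_m$.

A \emph{word} $w$ of length $|w|=\ell\geq1$ is a sequence of pairs $(i_j,\epsilon_j)\in\{1,\ldots,k\}\times\{\pm1\}$, not necessarily reduced. Put $x_0=1$, $x_j=s_{i_j}^{\epsilon_j}x_{j-1}$ and $w(S)=x_\ell$. Let $z_j$ be the tail of the $j$th edge of this path, so that $z_j=x_{j-1}$ if $\epsilon_j=1$ and $z_j=x_j$ otherwise. Define $\Phi_{w,i,m}\colon V_m\to V_m$ by
\[
\Phi_{w,i,m}(\xi)=\sum_{j\,:\,i_j=i}\epsilon_j\,\xi(z_j)/z_j' .
\]

\begin{defn}
The tuple $S$ is \emph{transverse} if there exists $\kappa>0$ such that, for all $w$, $i$ and $m\geq 1$,
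\[
w(S)\in K_{2m}\ \Longrightarrow\ \rank\Phi_{w,i,m}\leq\kappa(|w|+\log m).
\]
\end{defn}

\begin{lem}\label{generic}
Almost every $S\in G^k$ is transverse.
\end{lem}

\begin{proof}
Replace $s_i$ by $s_iu$, where $u=t+\xi\in K_m$. By induction along the path, $w(S)$ is multiplied on the right by a product of the elements $z_j^{-1}u^{\epsilon_j}z_j$ with $i_j=i$. Modulo $K_{2m}$ this product is $t+\Phi_{w,i,m}(\xi)$. The set of $\xi\in V_m$ for which the new value lies in $K_{2m}$ is therefore empty or a coset of $\ker\Phi_{w,i,m}$.

Now $\Phi_{w,i,m}$ is determined by $S$ modulo $K_m$. Conditionally on $S$ modulo $K_m$, the probability that $w(S)\in K_{2m}$ is thus at most $q^{-\rank\Phi_{w,i,m}}$. For fixed $m$, the probability that some pair $(w,i)$ satisfies both $w(S)\in K_{2m}$ and $q^{\rank\Phi_{w,i,m}}>(4k)^{|w|}m^2$ is at most
\[
k\sum_{\ell\geq1}(2k)^\ell(4k)^{-\ell}m^{-2}=km^{-2}.
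\]
By the Borel--Cantelli lemma this happens, almost surely, for only finitely many $m$. These are absorbed by increasing $\kappa$, since the rank is at most $m$.
\end{proof}

\emph{From now until the end of Section \ref{Gap}, $S$ is a fixed transverse tuple.} Constants may depend on $S$, $q$ and $k$.

\begin{propn}\label{cycle}
There exists $C_0\geq1$ with the following property. Let $1\leq a\leq n$, and let $c$ be an edge of $X_a$. Suppose that a closed path of length $\ell$ in $X_n$ passes over $c$ exactly $r\geq1$ times, counting both directions. Let $y_1,\ldots,y_r$ be the tails of the edges used in these passages, in any order. Then
\[
n\leq C_0q^{2a}\Big(\sum_{j=2}^r\omega(y_1,y_j)+r(\ell+\log n)\Big).
\]
\end{propn}

\begin{proof}
We may assume that $n\geq2$ and that $\omega(y_1,y_j)<n$ for all $j\geq2$. After a right translation the path starts at $1$, and so spells a word $w$ with $w(S)\in K_n$. Let $m=\lfloor n/2\rfloor$, let $i$ be the label of $c$, and let $\Phi=\Phi_{w,i,m}$. We regard the $y_j$ as elements of $G$, namely as those of the tails $z_j$ with $i_j=i$ which lie over the tail of $c$. Put
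\[
h=\sum_{j=2}^r\nu(y_1-y_j)=\sum_{j=2}^r\omega(y_1,y_j)+r-1.
\]

Let $\mathcal{R}$ be the set of the $Q=q^{a-1}$ polynomials in $G$ of degree at most $a$. It is a transversal to $K_a$. Let $z_*\in\mathcal{R}$ represent the tail of $c$, and define
\[
P_0(Z)=\prod_{z\in\mathcal{R}\setminus\{z_*\}}(Z-z)\in\F_q[[t]][Z].
\]
Since $\mathcal{R}$ is a coset of an additive group, the number $\nu_0=\sum_{z\in\mathcal{R}\setminus\{\tilde z\}}\nu(\tilde z-z)$ is the same for all $\tilde z\in\mathcal{R}$. Also $\nu_0+1\leq aQ$. Let $y\in G$ be congruent to $\tilde z\in\mathcal{R}$ modulo $K_a$. If $\tilde z=z_*$, then $\nu(P_0(y))=\nu_0$. Otherwise
\[
\nu(P_0(y))=\nu_0-\nu(\tilde z-z_*)+\nu(y-\tilde z)\geq\nu_0+1 .
\]

Let $\pi$ be the least power of $p$ exceeding $h$, so that $\pi\leq p(h+1)$. Set
\[
P(Z)=P_0(Z)^{\pi}\prod_{j=2}^r(Z-y_j)=\sum_d c_d(t)Z^d .
\]
In characteristic $p$ the polynomial $P_0^\pi$ has at most $Q$ monomials. Hence at most $Qr$ of the $c_d$ are non-zero, however large $\pi$ may be. We have
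\[
H:=\nu(P(y_1))=\pi\nu_0+h<\pi(\nu_0+1)\leq p\,aQ(h+1).
\]
On the other hand $P(y_j)=0$ for $j\geq2$, and $\nu(P(y))\geq\pi(\nu_0+1)>H$ whenever $y\not\equiv z_*\bmod K_a$.

Consider the endomorphism of $V_m$ given by
\[
\Psi(\xi)=\sum_dc_d(t)\,\Phi(t^d\xi)=\sum_{j\,:\,i_j=i}\epsilon_jP(z_j)\,\xi(z_j)/z_j' .
\]
The first expression shows that $\rank\Psi\leq Qr\rank\Phi$. In the second, the term belonging to $y_1$ has strictly smaller valuation than all the others. So $\Psi(t^u)$ has valuation exactly $u+H$ for $m<u\leq2m-H$, and $\rank\Psi\geq m-H$. By transversality,
\[
m\leq p\,aQ(h+1)+Qr\kappa(\ell+\log m).
\]
Since $n\leq3m$ and $aQ\leq q^{2a}$, we may take $C_0=3(p+\kappa)$.
\end{proof}

The case $a=1$ gives a weak bound on the girth, from which we shall start.

\begin{lem}\label{girth}
There exists $C_1$ such that $\log n\leq C_1\log^2(2g(n))$ for all $n$. There exists $c_1>0$ such that, for each $\delta\in(1,2]$ and all $n$ sufficiently large in terms of $\delta$,
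\[
\Theta(\delta,n)\geq\exp\big(c_1\sqrt{\log n}\big).
\]
\end{lem}

\begin{proof}
Let $N_j=\sup\{n:g(n)\leq2^j\}$ for $j\geq0$, and let $N_{-1}=0$. Suppose that $g(n)\leq2^j$, and take a shortest cycle in $X_n$. Apply Proposition \ref{cycle} with $a=1$ and with $c$ the image of one of its edges. The tails $y_1,\ldots,y_r$ are distinct vertices of the cycle. Any two are joined by a non-backtracking path of length at most $2^{j-1}$, and this path closes up in $X_\omega$, where $\omega$ is the value of $\omega(\cdot,\cdot)$ on the pair. Hence $\omega\leq N_{j-1}$, and
\[
n\leq C_0q^22^j(N_{j-1}+2^j+\log n).
\]
Using $\log n\leq\sqrt n$, we get $N_j\leq C2^j(N_{j-1}+2^j)$ for a constant $C$. By induction $N_j$ is finite and $\log N_j=O((j+1)^2)$. This proves the first claim.

By the Moore bound for irregular graphs \cite{AHL}, a graph of average degree $D\geq2$ and girth $g\geq3$ has at least $(D-1)^{g/2-1}$ vertices. So $\Theta(\delta,n)\geq(g(n)/2-1)\log(2\delta-1)$ for large $n$, and the second claim follows from the first.
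\end{proof}

\section{Expansion of Small Sets}\label{SmallSection}

Our aim is to show that $\Theta(\delta,n)$ grows linearly in $n$. The following recursion is the core of the paper. Its important feature is that the loss $\eta$ in density may be as small as we please.

\begin{propn}\label{growth}
For each $\eta\in(0,1)$ there is an integer $b\geq16$, with
\[
\log b\leq\exp\big(C_2\log^2(2/\eta)\big)
\]
for a constant $C_2$, such that the following holds. Let $1<\delta\leq2-\eta$, let $r\geq2$ and $n\geq br$ be integers, and put $m_1=\lfloor n/(br)\rfloor$, $m_2=\lfloor n/b\rfloor$. If $\Theta(\delta,m_1)\geq b\log r$, then
\[
\Theta(\delta+\eta,n)\geq\min\Big\{\frac r4\,\Theta(\delta,m_2),\ \frac{n}{br^2}-\log n\Big\}.
\]
\end{propn}

\begin{proof}
Let $R$ be the least even integer with $R\geq8/\eta$, and let $a$ be least with $g(a)>R$. Put
\[
\theta=\frac1{kq^a},\qquad\zeta=\frac{\eta\theta}{16k},\qquad\Lambda=\frac{16k}{\eta}\log(2/\theta)\log(2k+1).
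\]
Let $b$ be the least integer with $b\geq32C_0q^{2a}/\zeta$ and $b\geq8(\Lambda+2)$. Then $\log b=O(a+\log(2/\eta))$, so Lemma \ref{girth} gives the stated bound on $b$. Note that $a\leq b\leq n$.

Let $Y\subseteq X_n$ be a subgraph of density at least $\delta+\eta$ with the least possible number $v$ of vertices. By minimality,
\begin{equation}\label{minimal}
\text{every set $Z$ of vertices of $Y$ meets at least $(\delta+\eta)|Z|$ edges of $Y$.}
\end{equation}
Indeed, otherwise deleting $Z$ would leave a smaller subgraph of density at least $\delta+\eta$.

\medskip
\emph{Step 1: marked edges.} There is an edge $c$ of $X_a$ over which lie at least $\theta v$ edges of $Y$. Call these edges \emph{marked}, and call their ends \emph{terminals}. As $c$ is not a loop, each terminal meets exactly one marked edge. Let $Y_0$ be $Y$ with the marked edges removed.

Distinct terminals are at distance at least $R$ in $Y_0$. For a shortest path between them projects to a non-backtracking path in $X_a$ which avoids $c$ and has both ends on $c$, and $g(a)>R$. We deduce that if $W$ is a connected subgraph of $Y_0$ of density less than $\delta$, containing $\tau(W)$ terminals, then
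\begin{equation}\label{terminals}
e(W)+\tau(W)\leq(\delta+\eta/4)\,v(W).
\end{equation}
If $v(W)\geq R/2$, then the balls in $W$ of radius $R/2-1$ about the terminals are disjoint and have at least $R/2$ vertices each, so $\tau(W)\leq2v(W)/R\leq\eta v(W)/4$. If $v(W)<R/2$, then $W$ is a tree with at most one terminal, and the left side of (\ref{terminals}) is at most $v(W)$.

\medskip
\emph{Step 2: clusters.} We partition the vertices by the usual ball-growing procedure \cite{Aw}. Choose a vertex of $Y_0$, and let $B_j$ be the ball of radius $j$ about it. Take the least $j$ with $|B_{j+1}|\leq(1+\zeta)|B_j|$. Declare $B_j$ to be a \emph{cluster}, delete it, and repeat in the graph that remains. Since $(1+\zeta)^j\leq v$, each cluster spans a connected subgraph of $Y_0$ of diameter at most
\[
L=4\zeta^{-1}\log v .
\]
At most $2k\zeta v=\eta\theta v/8$ edges of $Y_0$ join different clusters. Remove them, and call the resulting graph $Y_1$. Its components are the clusters.

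\medskip
\emph{Step 3: non-concentration.} Let $m\leq n$, and let $M\geq1$ satisfy $\log M+\Lambda<\Theta(\delta,m)$. Let $Z$ be a set of vertices of $Y$ whose intersection with each cluster has at most $M$ images in $X_m$. We claim that
\begin{equation}\label{nonconc}
|Z|<\theta v/2 .
\end{equation}

Suppose not, and let $Z_j$ be the $j$-neighbourhood of $Z$ in $Y_1$. As $|Z_j|\leq v$, there exists $j\leq16k\eta^{-1}\log(2/\theta)$ with $|Z_{j+1}|\leq(1+\eta/(8k))|Z_j|$. Let $W$ be a component of the subgraph of $Y_1$ induced on $Z_j$. It lies in a single cluster, so its image in $X_m$ has at most $M(2k+1)^j\leq Me^\Lambda$ vertices. By Lemma \ref{proj}, $W$ has density less than $\delta$, and (\ref{terminals}) applies to it.

Now count the edges of $Y$ meeting $Z_j$. By (\ref{terminals}), the marked ones and the edges of $Y_1$ inside $Z_j$ together number at most $(\delta+\eta/4)|Z_j|$. At most $2k|Z_{j+1}\setminus Z_j|\leq\eta|Z_j|/4$ edges of $Y_1$ leave $Z_j$. At most $\eta\theta v/8\leq\eta|Z_j|/4$ edges were removed in Step 2. The total is at most $(\delta+3\eta/4)|Z_j|$, contradicting (\ref{minimal}). This proves (\ref{nonconc}).

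\medskip
\emph{Step 4: pruning.} Write $\Theta_i=\Theta(\delta,m_i)$, and let $N=\lceil e^{\Theta_2/2}\rceil$. We have $\Theta_2\geq\Theta_1\geq b\log r$, so $\Lambda+2\leq\Theta_1/4$ and $\log r\leq\Theta_1/16$. Hence
\[
\log(2r)+\Lambda<\Theta_1,\qquad\log(2N)+\Lambda<\Theta_2,\qquad\log(N/r)\geq\Theta_2/4 .
\]
We shall discard some marked edges. A terminal is \emph{live} if its marked edge has not been discarded. A cluster is \emph{poor} if its live terminals can be split into a set with at most $2r$ images in $X_{m_1}$ and a set with at most $2N$ images in $X_{m_2}$. As long as some poor cluster contains a live terminal, discard all the marked edges meeting that cluster.

Each cluster is treated at most once. Charge each discarded edge to one of its ends in the cluster being treated. The charged terminals form a union of two sets to which Step 3 applies, one with $(m,M)=(m_1,2r)$ and the other with $(m,M)=(m_2,2N)$. So fewer than $\theta v$ edges are discarded. When the process stops, there is therefore a live terminal, and no cluster containing a live terminal is poor.

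\medskip
\emph{Step 5: counting paths.} Starting from a fixed live terminal, we build a family of paths in $r$ stages. Suppose that a path has crossed $j<r$ marked edges and ends at a live terminal. The images of these edges in $X_{m_1}$ have at most $2r$ ends. The cluster we have reached is not poor. So its live terminals which lie over none of those ends have more than $2N$ images in $X_{m_2}$. We can thus choose $N$ of them whose marked edges have distinct images in $X_{m_2}$. Extend the path in $N$ ways, by walking inside the cluster to one of the chosen terminals and crossing its marked edge.

This produces $N^r$ paths in $Y$, each of length at most $r(L+1)$. Each path crosses $r$ marked edges, which have distinct images in $X_{m_1}$, and hence in $X_{m_2}$. A path is determined by the sequence of these images in $X_{m_2}$, so at most $r!$ paths share the same \emph{set} of images.

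If $N^r\leq r!\,v$, then $\log v\geq r\log(N/r)\geq r\Theta_2/4$, and we are done. Otherwise two of the paths, $\Gamma$ and $\Gamma'$, end at the same vertex and have different sets of images. Choose a marked edge of $\Gamma$ whose image in $X_{m_2}$ is not the image of a marked edge of $\Gamma'$, and let $y_1$ be its tail. Following $\Gamma$ and returning along $\Gamma'$ gives a closed path of length $\ell\leq2r(L+1)$, which passes over $c$ exactly $2r$ times. Let $y_2,\ldots,y_{2r}$ be the tails for the other passages.

Those $y_j$ belonging to $\Gamma$ satisfy $\omega(y_1,y_j)<m_1$. Those belonging to $\Gamma'$ satisfy $\omega(y_1,y_j)<m_2$, and at most one of them has $\omega(y_1,y_j)\geq m_1$. So
\[
\sum_{j=2}^{2r}\omega(y_1,y_j)\leq m_2+2rm_1\leq3n/b .
\]
Proposition \ref{cycle} and the inequality $C_0q^{2a}\leq b\zeta/32$ now give
\[
n\leq\frac{b\zeta}{32}\Big(\frac{3n}b+\frac{16r^2}{\zeta}\log v+4r^2+2r\log n\Big)\leq\frac n2+\frac{br^2}2(\log v+\log n).
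\]
Therefore $\log v\geq n/(br^2)-\log n$.
\end{proof}

Roughly speaking, the proposition improves a lower bound $\beta$ for $\Theta/n$ to $\beta^{2/3}/b$. The rapid convergence of this map compensates for the growth of $b$ as $\eta\to0$.

\begin{propn}\label{linear}
For every $\delta\in(1,2]$ there exists $c>0$ such that $\Theta(\delta,n)\geq cn$ for all sufficiently large $n$.
\end{propn}

\begin{proof}
Put $\eta_j=(\delta-1)/(4(j+1)^2)$, $\delta_0=\delta$ and $\delta_{j+1}=\delta_j-\eta_j$. Then $\delta_j\geq(1+\delta)/2$ for all $j$. Let $b_j$ be the integer attached to $\eta_j$ by Proposition \ref{growth}. For a constant $C$ depending on $\delta$ we have
\begin{equation}\label{bj}
\log b_j\leq\exp\big(C\log^2(j+2)\big).
\end{equation}
Let $n$ be large and $J=\lceil3\log\log n\rceil$. Define $n_0=n$ and $n_{j+1}=\lfloor n_j/b_j\rfloor$. By (\ref{bj}), $\sum_{j<J}\log(8b_j)\leq(\log n)^{o(1)}$. In particular $n_j=n^{1-o(1)}$, uniformly for $j\leq J$. Define
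\[
\beta_J=1/n,\qquad\beta_j=\beta_{j+1}^{2/3}/(8b_j)\quad(0\leq j<J).
\]
Then $1/n\leq\beta_j<1$ for all $j$.

We prove by downward induction that $\Theta(\delta_j,n_j)\geq\beta_jn_j$. For $j=J$ this follows from Lemma \ref{girth}. Let $j<J$ and $r=\lceil\beta_{j+1}^{-1/3}\rceil$, so that $2\leq r\leq2\beta_{j+1}^{-1/3}\leq2n^{1/3}$. Then $\lfloor n_j/(b_jr)\rfloor\geq n^{1/2}$, and Lemma \ref{girth} gives
\[
\Theta\big(\delta_{j+1},\lfloor n_j/(b_jr)\rfloor\big)\geq\exp\big(\tfrac12c_1\sqrt{\log n}\big)\geq b_j\log r .
\]
So Proposition \ref{growth} applies, and $\Theta(\delta_j,n_j)$ is at least the smaller of
\[
\frac r4\beta_{j+1}n_{j+1}\geq\beta_jn_j\qquad\text{and}\qquad\frac{n_j}{b_jr^2}-\log n_j\geq2\beta_jn_j-\log n .
\]
As $\beta_jn_j\geq n^{1/3-o(1)}\geq\log n$, the induction is complete.

Finally,
\[
\log(1/\beta_0)=(2/3)^J\log n+\sum_{j<J}(2/3)^j\log(8b_j).
\]
The first term is at most $1$. By (\ref{bj}), the sum is bounded independently of $n$.
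\end{proof}

For non-empty $A\subseteq G_n$, let $\partial A$ be the set of edges of $X_n$ with exactly one end in $A$, and put $h(A)=|\partial A|/|A|$. Then $|\partial A|=\sum_i|s_iA\,\triangle\,A|$, and the subgraph induced on $A$ has density $k-h(A)/2$.

\begin{proof}[Proof of Theorem \ref{small}]
By Lemma \ref{generic} we may assume that $S$ is transverse, and we may take $\epsilon\leq2$. If $h(A)<2k-2-\epsilon$, then $A$ spans a subgraph of density greater than $1+\epsilon/2$. Apply Proposition \ref{linear} with $\delta=1+\epsilon/2$, and halve the constant $c$.
\end{proof}

\section{A Product Theorem}\label{Products}

In this section and the next we assume that $p\geq3$, and that $S$ generates an open subgroup $U$ of $G$. Fix $d\geq1$ with $K_d\subseteq U$. We write $\Sigma^j$ for the set of products of $j$ elements of a set $\Sigma$.

\begin{propn}\label{product}
For all $c,\epsilon\in(0,1)$ there exist $\sigma\in(0,1)$ and $j_0\in\mathbb{N}$ such that the following holds for all sufficiently large $n$, with $m=\lfloor\sigma n\rfloor$. Let $\Sigma\subseteq G_n$ be a symmetric set containing $1$ and the image of $S$. If the image of $\Sigma$ in $G_m$ has at least $e^{cm}$ elements, then $|\Sigma^{j_0}|\geq q^{(1-\epsilon)n}$.
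\end{propn}

As in the Solovay--Kitaev procedure, we use commutators to reach deep levels of the filtration \cite{Br}, and conjugation to vary the elements found there \cite{Ku}. The following notion lets us treat many levels at once.

\begin{defn}
Let $\mathbf{D}=(D_1,\ldots,D_{n-1})$ be a sequence of non-empty subsets of $\F_q$. A \emph{$\mathbf{D}$-tree} in a set $A\subseteq G_n$ is a map $\phi\colon\prod_jD_j\to A$ such that
\[
\phi(u)-\phi(\tilde u)\equiv(u_j-\tilde u_j)t^{j+1}\bmod t^{j+2}
\]
whenever $u$ and $\tilde u$ agree in all co-ordinates before the $j$th. The tree \emph{branches} at the levels $j$ with $|D_j|>1$.
\end{defn}

A tree is injective, and restricting to subsets of the $D_j$ gives another tree.

\begin{lem}\label{trees}
Let $A,A'\subseteq G_n$.
\begin{itemize}
\item[(i)] If $A$ is non-empty, there are at least $|A|$ vectors $(\delta_j)\in\F_q^{n-1}$ for which $A$ contains a $(\{0,\delta_j\})_j$-tree.
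\item[(ii)] If $A$ contains a $\mathbf{D}$-tree and $A'$ contains a $\mathbf{D}'$-tree, then $AA'$ contains a $(D_j+D_j')_j$-tree.
\item[(iii)] Let $g\in G_n$ have depth $i$ and leading coefficient $\lambda$. Suppose that $A$ contains a $\mathbf{D}$-tree whose set $E$ of branching levels satisfies $i+j<n$ and $j\not\equiv i\bmod p$ for all $j\in E$. Then $\{xgx^{-1}:x\in A\}$ contains a $\mathbf{D}'$-tree, where $D'_{i+j}=(j-i)\lambda D_j$ for $j\in E$, and $D'_l=\{0\}$ for all other $l$.
\end{itemize}
\end{lem}

\begin{proof}
(i) This is a variant of the counting argument for shattered sets; compare \cite{ARS}. Identify a series with its vector of coefficients. The assertion then concerns subsets $A\subseteq\F_q^N$, and we induct on $N$, the case $N=0$ being trivial. Let $\mathcal{P}(A)$ be the set of vectors in question, and let $A_\alpha\subseteq\F_q^{N-1}$ be the fibre of $A$ with first co-ordinate $\alpha$. For $\delta'\in\F_q^{N-1}$ put $I=\{\alpha:\delta'\in\mathcal{P}(A_\alpha)\}$. Then $(\delta_1,\delta')\in\mathcal{P}(A)$ for every $\delta_1\in I-I$, and $|I-I|\geq|I|$. Summing over $\delta'$ gives $|\mathcal{P}(A)|\geq\sum_\alpha|\mathcal{P}(A_\alpha)|\geq|A|$.

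(ii) For each $j$ and each $w_j\in D_j+D_j'$, fix a decomposition $w_j=u_j+u_j'$. Send $w$ to $\phi(u)\phi'(u')$. This is a tree, by (\ref{biinv}) and the identity $xy-\tilde x\tilde y=(xy-\tilde xy)+(\tilde xy-\tilde x\tilde y)$.

(iii) Let $x=\phi(u)$ and $y=\phi(\tilde u)$, where $u$ and $\tilde u$ first differ at $j\in E$. Then $z=y^{-1}x$ has depth $j$ and leading coefficient $u_j-\tilde u_j$. By (\ref{biinv}), $xgx^{-1}-ygy^{-1}$ has the same lowest term as $zg-gz$. By (\ref{comm}) this term is $(j-i)\lambda(u_j-\tilde u_j)t^{i+j+1}$. So $u\mapsto\phi(u)g\phi(u)^{-1}$ is the required tree, after reindexing.
\end{proof}

\begin{proof}[Proof of Proposition \ref{product}]
Call an element \emph{short} if it lies in $\Sigma^j$ for some $j$ bounded independently of $n$ and $\Sigma$. Each construction below is applied only a bounded number of times. Since $K_d\subseteq U$, there are short elements of any fixed depth $i\geq d$, with any non-zero leading coefficient.

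\medskip
\emph{Step 1: a first tree.} If $c'>0$ is small in terms of $c$ and $q$, then for large $m$ fewer than $e^{cm}$ vectors in $\F_q^{m-1}$ have at most $c'm$ non-zero entries. Apply Lemma \ref{trees} (i) in $G_m$, lift the resulting tree to $\Sigma$, and retain the branching levels in one residue class modulo $p$. With $\theta=c'/p$, we obtain a $(\{0,\delta_j\})_j$-tree $\phi$ in $\Sigma$ whose set $E$ of branching levels satisfies
\[
E\subseteq[1,m-1],\qquad|E|\geq\theta m,\qquad E\subseteq e_*+p\Z
\]
for some $e_*$. Every $j\in E$ is the depth of an element of $\Sigma^2$. Put $r_0=\lceil4/\theta\rceil$, and fix $\sigma=\epsilon/(4r_0+6)$.

\medskip
\emph{Step 2: all large depths.} We claim that for $2r_0m\leq i<n$ there are short elements of depth $i$ with any non-zero leading coefficient.

Let $e_0=2d+p$. Suppose that $x$ is short of depth $i$, and that $e\geq e_0$ is bounded, with $i+e<n$. As $p\geq3$, there exists $a\in[d,d+p)$ with $a\not\equiv i$ and $2a\not\equiv e-i\bmod p$. Take short $y,y'$ of depths $a$ and $e-a$. By (\ref{comm}), $[[x,y],y']$ has depth $i+e$, and we can prescribe its leading coefficient by the choice of $y'$. Call this \emph{shifting} $x$ by $e$.

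Next let $x,x'$ be short of depths $i,i'$, and let $e\in\{2e_0+1,2e_0+2\}$, with $i+i'+e<n$. Choose $e_1\in\{e_0,e_0+1\}$ with $i+e_1\not\equiv i'\bmod p$. Shift $x$ by $e_1$, take the commutator with $x'$, and shift by $e-e_1$. The result is short of depth $i+i'+e$, with prescribed leading coefficient. By induction, the claim holds for every $i<n$ which is a sum of boundedly many elements of
\[
F=E+\{2e_0+1,2e_0+2\}.
\]

Let $f=\max F$, so that $\theta m\leq|F|\leq f\leq2m$. The image $\bar F$ of $F$ in $\Z/f\Z$ has $|F|$ elements, including two consecutive residues. Let $H$ be the stabiliser of the $r_0$-fold sumset $r_0\bar F$. Kneser's theorem \cite[Chapter 4]{Na} states that $|r_0\bar F|\geq r_0|\bar F+H|-(r_0-1)|H|$. If $H$ were a proper subgroup, then $|\bar F+H|\geq2|H|$, and so $|r_0\bar F|\geq r_0|F|/2\geq f$, which is absurd. Hence $r_0\bar F=\Z/f\Z$. Every $i$ with $r_0f\leq i<n$ is therefore a sum of $r_0$ elements of $F$ and at most $n/f=O(1/(\theta\sigma))$ further copies of $f$. This proves the claim.

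\medskip
\emph{Step 3: moving the tree.} Let $I=[(2r_0+1)m,\,n-m]\cap\Z$. We claim that for each $i\in I$ there is a tree of short elements with $D_j=\F_q$ for all $j\in E+i$.

Suppose that $i\not\equiv e_*\bmod p$. For each $\lambda\in\F_q^\times$, apply Lemma \ref{trees} (iii) to $\phi$ and a short element of depth $i$ and leading coefficient $\lambda$. Multiply these $q-1$ trees together by Lemma \ref{trees} (ii). Since $\sum_\lambda\{0,\lambda\delta\}=\F_q$ for any $\delta\neq0$, the claim follows.

If $i\equiv e_*$, choose $i_0\in[d,d+p)$ with $i_0\not\equiv0,e_*\bmod p$. Lemma \ref{trees} (iii) first moves the branching levels of $\phi$ to $E+i_0$. We then proceed as before with $i-i_0$ in place of $i$. This is allowed because $i-i_0\geq2r_0m$ and $i-i_0\not\equiv e_*+i_0\bmod p$.

\medskip
\emph{Step 4: covering.} Choose $i_1,\ldots,i_u$ independently and uniformly from $I$. An integer $j\in[(2r_0+2)m,\,n-m]$ lies in $E+i$ for $|E|$ values of $i\in I$. So it misses all of the sets $E+i_l$ with probability at most $(1-\theta m/n)^u$. This is at most $\epsilon/2$ for some bounded $u$. For a suitable choice, the sets $E+i_l$ thus cover at least
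\[
n-(2r_0+3)m-\epsilon n/2\geq(1-\epsilon)n
\]
levels. The product of the corresponding trees from Step 3 has $D_j=\F_q$ at all of these levels. It consists of at least $q^{(1-\epsilon)n}$ short elements.
\end{proof}

\section{The Spectral Gap}\label{Gap}

We first extend expansion from sets of size $e^{cn}$ to sets of size $q^{7n/8}$. A set with small boundary is intersected with its right translates until it resembles an approximate group.

\begin{lem}\label{intersect}
Let $\Delta>1$, and let $A\subseteq G_n$ satisfy $h(A)\leq1/10$. Then at least one of the following holds.
\begin{itemize}
\item[(i)] There is a non-empty $A'\subseteq A$ with $|A'|\leq|A|/\Delta$ and $h(A')\leq120k\,h(A)$.
\item[(ii)] There is a non-empty $B\subseteq A$ with $h(B)\leq1/4$ and $|B^{-1}B|\leq4\Delta^2|B|$.
\end{itemize}
\end{lem}

\begin{proof}
Put $A_g=A\cap Ag$. Then $|A_g|$ is the number of pairs $(x,y)\in A\times A$ with $x^{-1}y=g$, so $\sum_g|A_g|=|A|^2$. An edge of $\partial A_g$ lies in $\partial A$ or in $\partial(Ag)$, and its inner end belongs to both $A$ and $Ag$. Hence $\sum_g|\partial A_g|\leq2|A||\partial A|$.

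Let $P=\{g:|A_g|>|A|/\Delta\}$. This set is symmetric, and $|P|\leq\Delta|A|$. If $\sum_{g\notin P}|A_g|\geq|A|^2/(60k)$, then some $A_g$ with $g\notin P$ satisfies (i).

Otherwise, let $B$ be the set of $x\in A$ such that $x^{-1}y\in P$ for at least two thirds of the $y\in A$. Then $|A\setminus B|\leq|A|/(20k)$. So $|B|\geq39|A|/40$ and $|\partial B|\leq|\partial A|+2k|A\setminus B|\leq|A|/5$, whence $h(B)\leq1/4$. For $x,x'\in B$, the identity $x^{-1}x'=(x^{-1}y)(y^{-1}x')$ gives at least $|A|/3$ factorisations of $x^{-1}x'$ into two elements of $P$. Thus $|B^{-1}B|\leq3|P|^2/|A|\leq4\Delta^2|B|$.
\end{proof}

The next lemma is due to Tao \cite{Tao}, combined with Ruzsa's covering argument. We include its short proof.

\begin{lem}\label{sym}
Let $B$ be a non-empty subset of a finite group with $|B^{-1}B|\leq M|B|$, and let $\Sigma=\{x:|B\cap xB|\geq|B|/(2M)\}$. Then $\Sigma$ is symmetric, $|\Sigma^j|\leq(2M)^{2j+1}|B|$ for all $j\geq1$, and $B$ is covered by at most $(2M)^4$ right translates of $\Sigma^2$.
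\end{lem}

\begin{proof}
Symmetry is clear. Let $g=b_0^{-1}x_1\cdots x_jb_{j+1}$, with $b_0,b_{j+1}\in B$ and $x_i\in\Sigma$. Each $x_i$ can be written as $b_i\tilde b_i^{-1}$, with $b_i,\tilde b_i\in B$, in at least $|B|/(2M)$ ways. Different choices give different factorisations $g=(b_0^{-1}b_1)(\tilde b_1^{-1}b_2)\cdots(\tilde b_j^{-1}b_{j+1})$ into $j+1$ elements of $B^{-1}B$. Hence $|B^{-1}\Sigma^jB|\leq(2M)^{2j+1}|B|$.

The sum $\sum_x|B\cap xB|^2$ counts the solutions in $B$ of $b_1^{-1}b_2=b_3^{-1}b_4$. By Cauchy--Schwarz it is at least $|B|^3/M$. The elements $x\notin\Sigma$ contribute at most $|B|^3/(2M)$, so $|\Sigma|\geq|B|/(2M)$. Take a maximal $F\subseteq B$ for which the sets $\Sigma f$, $f\in F$, are disjoint. Then $|F|\leq|\Sigma B|/|\Sigma|\leq(2M)^4$ and $B\subseteq\Sigma^2F$.
\end{proof}

\begin{propn}\label{medium}
There exists $\gamma>0$ such that, for all sufficiently large $n$, every non-empty $A\subseteq G_n$ with $|A|\leq q^{7n/8}$ has $h(A)\geq\gamma$.
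\end{propn}

\begin{proof}
Let $c\in(0,1)$ be given by Proposition \ref{linear} for $\delta=3/2$. Let $\sigma$ and $j_0$ be given by Proposition \ref{product} for the parameters $c/2$ and $1/16$, and put $m=\lfloor\sigma n\rfloor$. Fix $\tau>0$ so small that $\Delta=e^{\tau n}$ and $M=4\Delta^2$ satisfy
\[
(2M)^4\leq e^{cm/2},\qquad(2M)^{4j_0+1}<q^{n/16}
\]
for all large $n$. Put $\gamma=\frac1{10}(120k)^{-(\log q)/\tau}$, and suppose that $h(A)<\gamma$.

Apply Lemma \ref{intersect} repeatedly, replacing $A$ by $A'$ whenever (i) holds. This can happen at most $(\log q)/\tau$ times, so the hypothesis $h\leq1/10$ persists. We arrive at $B\subseteq A$ with $h(B)\leq1/4$ and $|B^{-1}B|\leq M|B|$.

The set $B$ spans a subgraph of density at least $3/2$. By Lemma \ref{proj} it has at least $e^{cm}$ images in $G_m$. Let $\Sigma$ be as in Lemma \ref{sym}. Then $\Sigma^2$ has at least $e^{cm/2}$ images in $G_m$. Also $\Sigma$ contains $1$ and each $s_i$, since $|B\cap s_iB|\geq3|B|/4$. Proposition \ref{product}, applied to $\Sigma^2$, gives $|\Sigma^{2j_0}|\geq q^{15n/16}$. But Lemma \ref{sym} gives $|\Sigma^{2j_0}|<q^{n/16}|B|\leq q^{15n/16}$, a contradiction.
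\end{proof}

Sets larger than this are handled by the multiplicity argument of Sarnak and Xue \cite{SX}. It requires a lower bound for the degrees of representations.

\begin{lem}\label{degree}
For all sufficiently large $n$, every irreducible complex representation $\pi$ of $U/K_n$ which is non-trivial on $K_{n-1}/K_n$ has degree at least $q^{n/4}$.
\end{lem}

\begin{proof}
The central subgroup $K_{n-1}/K_n$ acts through a non-trivial character $\chi_0$. Let $l=\lceil n/2\rceil$. Let $\chi$ be a character of the abelian normal subgroup $K_l/K_n$ which occurs in $\pi$. It extends $\chi_0$, and $\deg\pi$ is at least the index of its stabiliser in $U/K_n$.

Suppose that $x$ has depth $j$, where $d\leq j\leq n-1-l$ and $2j\not\equiv n-1\bmod p$. As $y$ runs over $K_{n-1-j}\subseteq K_l$, the commutator $[x,y]$ takes every value in $K_{n-1}/K_n$, by (\ref{comm}). So $\chi(xyx^{-1})\chi(y)^{-1}=\chi_0([x,y])\neq1$ for some $y$. The stabiliser therefore has no element of depth $j$, and each such $j$ contributes a factor $q$ to its index. There are at least $n/3-O(1)$ such $j$.
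\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Lemma \ref{generic} we may assume that $S$ is transverse. Write $T=T_S$. It suffices to bound the eigenvalues of $T$ away from $\pm1$, uniformly over the non-trivial irreducible representations $\pi$ of $U$.

No such $\pi$ has $\pm1$ as an eigenvalue. An eigenvector would be multiplied by $\pm1$ under each $\pi(s_i)$. It would then be invariant, because $\pi(s_i)$ has odd order. We may therefore ignore finitely many $\pi$, and suppose that $\pi$ is as in Lemma \ref{degree} with $n$ large. Let $\lambda$ be an eigenvalue of $T$ in $\pi$.

We work in $\ell^2(U/K_n)$ with counting measure, and derive a Nash inequality in the standard way (see \cite{GMT}). Put $M=q^{7n/8}$ and
\[
\mathcal{E}(f)=\langle(1-T)f,f\rangle=\frac1{2k}\sum_{\text{edges }xy}(f(x)-f(y))^2 .
\]
Let $f\geq0$ have support of size at most $M$. Applying Proposition \ref{medium} to the level sets of $f^2$, and then Cauchy--Schwarz, we obtain
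\[
\gamma\|f\|_2^2\leq\sum_{\text{edges }xy}|f(x)^2-f(y)^2|\leq\big(2k\,\mathcal{E}(f)\big)^{1/2}\big(4k\|f\|_2^2\big)^{1/2}.
\]
So $\mathcal{E}(f)\geq\gamma'\|f\|_2^2$, where $\gamma'=\gamma^2/(8k^2)$. For an arbitrary probability vector $f$, apply this to $\max(f-1/M,0)$ to get
\[
\mathcal{E}(f)\geq\gamma'\big(\|f\|_2^2-2/M\big).
\]
Let $f_\tau=e^{-\tau(1-T)}\mathbf{1}_{\{1\}}$. Since $\frac{d}{d\tau}\|f_\tau\|_2^2=-2\mathcal{E}(f_\tau)$, we have $\|f_\tau\|_2^2\leq2/M+e^{-2\gamma'\tau}$. Choose $\tau$ with $2\gamma'\tau=n\log q$. Then
\[
e^{-2\tau}\tr e^{2\tau T}=|U/K_n|\,\|f_\tau\|_2^2\leq3q^{n/8}.
\]
All powers of $T$ have non-negative trace, and $\lambda$ has multiplicity at least $\deg\pi$ in the regular representation. Hence
\[
\tr e^{2\tau T}\geq\tr\cosh(2\tau T)\geq\tfrac12q^{n/4}e^{2\tau|\lambda|}.
\]
Together these give $q^{n(1-|\lambda|)/\gamma'}\geq q^{n/8}/6$. For large $n$ we conclude that $1-|\lambda|\geq\gamma'/10$.
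\end{proof}

\section{Diameters and Random Walks}\label{RW}

Let $p\geq3$ and $q=p^f$. Every integer $j\geq3$ is a sum of two positive integers which are incongruent modulo $p$. By (\ref{comm}), $K_3$ therefore lies in the closure of $[G,G]$, and hence in the Frattini subgroup of $G$. So a tuple generates $G$ if and only if it generates $G_3$, a group of order $p^{2f}$. The generating $k$-tuples thus form an open set, which is non-empty when $k\geq2f$.

\begin{proof}[Proof of Corollary \ref{rwcor}]
Let $\rho=\rho(G,S)$, which is less than $1$ by Theorem \ref{main}. Let $\mu_l$ be the law of the walk on $G_n$ at time $l$, and let $u$ be the uniform law. Then $\|\mu_l-u\|_2\leq\rho^l$. This gives the pointwise estimate and, by Cauchy--Schwarz, the upper bound for $d_n(l)$. The lower bound holds because $\mu_l$ is supported on at most $(2k)^l$ points.
\end{proof}

\begin{proof}[Proof of Corollary \ref{diamcor}]
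(i) By Corollary \ref{rwcor}, every element of $G_n$ has positive probability at time $l$ once $\rho^l<1/|G_n|$. Conversely, the words of length at most $l$ take at most $(2k+1)^l$ values.

(ii) Condition Haar measure on the event that $S$ generates $G$. By Theorem \ref{main} there exists $\gamma>0$ such that $\rho(G,S)\leq1-\gamma$ with probability at least $1-\epsilon$. For $n\geq3$ the image of $S$ is a uniformly random generating tuple of $G_n$, and $\rho(G_n,S)\leq\rho(G,S)$.
\end{proof}

\begin{rmrk}
By Rosenblatt's criterion \cite{Ro}, a spectral gap forces uniqueness of the invariant mean. Theorem \ref{main} therefore also settles the Banach--Ruziewicz problem for $\N_q$ when $p$ is odd: the Haar integral is the only mean on $L^\infty(\N_q)$ invariant under left translations. Invariance under almost any generating tuple already suffices.
\end{rmrk}

\end{document}
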